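\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage[left=3.2cm,right=3.2cm,top=2.5cm,bottom=3cm]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dd}{{\rm d}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\sK}{\mathsf K}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Open Problem}
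\numberwithin{equation}{section}

\title[Line formation in the heat flow conjecture]{The microscopic limit in the heat flow conjecture:\\ line formation and critical chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The heat flow conjecture of Hall and Ho turns the semicircle law of a Hermitian random matrix into the circular law. Do the evolved zeros also look like Ginibre eigenvalues at the scale of their spacing? We show that they do not, and we identify their local limit. For the GUE, and for all complex Wigner matrices with smooth entries, it is the zero set of the Bargmann transform of a white noise whose variance is a critical Gaussian multiplicative chaos. The limit does not depend on the entry distribution, the time or the non-real bulk point. The same point process arises from $\lfloor tn\rfloor$ derivatives of the characteristic polynomial of a Haar unitary matrix.

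This gives a rigorous description of line formation in these models. The zeros are organized in parallel stripes with an explicit random density profile, and the profile is the same along an entire chord of the disk. In particular, the law of large numbers fails in strips containing order $\sqrt n$ zeros.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and question}
For a polynomial $P_n$ of degree $n$, consider the heat flow and repeated differentiation,
\[
P_{t,n}:=\exp\Big(-\frac t{2n}\partial_z^2\Big)P_n,\qquad Q_{t,n}:=\partial_z^{\lfloor tn\rfloor}P_n .
\]
The macroscopic motion of the zeros is by now well understood. Limit laws are known for independent coefficients \cite{HK,HHJK}, for i.i.d.~roots by work of Jalowy \cite{Ja} and O'Rourke \cite{OR}, and for the heat flow of Gaussian elliptic matrices by work of Assiotis \cite{As}. Hall and Vu \cite{HV} treat the heat flow of arbitrary polynomials whose limiting root measure is compactly supported with Lipschitz Stieltjes transform.

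None of these limit laws sees the most conspicuous feature of the simulations: the evolved zeros arrange themselves along lines. This was observed in \cite{HK,HHJK} and discussed heuristically in \cite[Remark 2.11]{HJK}, and Jalowy \cite{Ja} poses its microscopic description, for i.i.d.~roots, as an open problem. Behind it lies a general question.
\begin{center}
\emph{Which point process do the evolved zeros form at the scale of their spacing,\\ and why does it contain lines?}
\end{center}

We answer it for the example at the origin of the heat flow conjecture \cite{HH}. Let $P_n(z)=\det(z-H_n)$ for a GUE matrix with limiting spectrum $[-2,2]$, and run the flow forward, that is, with $t=-\tau$ and $0<\tau<2$. Hall and Ho predicted that the zeros of $P_{-\tau,n}$ become uniform on
\[
\cE_\tau:=\Big\{x+iy:\frac{x^2}{(2-\tau)^2}+\frac{y^2}{\tau^2}<1\Big\}.
\]
They also proved that $\E|P_{-1,n}(z)|^2$ coincides, for every $n$ and $z$, with the second moment of the Ginibre characteristic polynomial. This suggests the Ginibre process as local limit. A second candidate is the zero set of the planar Gaussian analytic function, which the heat flow preserves up to scaling \cite{GAF}. It turns out that the limit is singular with respect to both.

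\subsection{The limiting process}
Let $G(z):=\sum_{j\ge1}\gamma_jz^j/\sqrt j$ on the unit disk $\D$, with i.i.d.~standard complex Gaussians $\gamma_j$. As $r\uparrow1$, the measures
\begin{equation}\label{eq:Mr}
M_r(\dd\theta):=(1-r^2)\sqrt{\log\tfrac1{1-r^2}}\;\big|e^{G(re^{i\theta})}\big|^2\frac{\dd\theta}{2\pi}
\end{equation}
converge weakly in probability to the \emph{critical Gaussian multiplicative chaos} $M_\T$ on the circle $\T$, see \cite{JS} and \cite[Proposition 1]{AN}. Almost surely, $M_\T$ is finite, has no atoms and has full support \cite{DRSV,JS}. We move it to the real line by
\begin{equation}\label{eq:M}
M(\dd s):=(1+s^2)^2\,\big[(\theta\mapsto\tan\tfrac\theta2)_\#M_\T\big](\dd s).
\end{equation}
A \emph{noise with control} $M$ is a linear family $W(g)$, $g\in L^2(M)$, which given $M$ is centered circular complex Gaussian with $\E[|W(g)|^2\mid M]=\int|g|^2\dd M$. Define a random entire function and its zero process by
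\begin{equation}\label{eq:f}
f(\zeta):=\int_\R e^{\zeta s-s^2/2}\,W(\dd s),\qquad \cZ:=\sum_{f(\zeta)=0}\delta_\zeta .
\end{equation}
If $M$ were Lebesgue measure, then $\cZ$ would be the zero set of the planar Gaussian analytic function. Convergence of point processes always means convergence in law for the vague topology.

\subsection{Local limit theorem under heat flow}
We call a Hermitian matrix $H_n$ a \emph{smooth complex Wigner matrix} if the variables $\sqrt nH_{jj}$, $\sqrt{2n}\Re H_{jk}$, $\sqrt{2n}\Im H_{jk}$, $j<k$, are i.i.d.~with mean $0$, variance $1$, tails bounded by $c^{-1}e^{-x^c}$, and a fixed density $e^{-V}$ such that $V$ and each of its derivatives grow at most polynomially. The GUE is an example. Our main result is the following.

\begin{theorem}\label{thm:heat}
Let $P_n$ be the characteristic polynomial of a smooth complex Wigner matrix, let $0<\tau<2$, and let $z_1,\dots,z_n$ be the zeros of $P_{-\tau,n}$. Put $\ell_n:=\sqrt{\tau(2-\tau)/(2n)}$. For every $z\in\cE_\tau\setminus\R$,
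\[
\sum_{j=1}^n\delta_{(z_j-z)/\ell_n}\Rightarrow\cZ .
\]
Moreover, take points $x+iy_1,\dots,x+iy_d\in\cE_\tau$ on one vertical chord, with $|y_1|,\dots,|y_d|$ distinct and non-zero. Then the $d$ local processes converge jointly to copies of $\cZ$ which share the same measure $M$ and are conditionally independent given $M$.
\end{theorem}

The restrictions on the $y_p$ reflect that $P_{-\tau,n}$ is a real polynomial. To see the lines, let
\begin{equation}\label{eq:Lambda}
\Lambda(u):=\frac1\pi\times\big(\text{variance of the probability measure proportional to }e^{-(s-u)^2}M(\dd s)\big).
\end{equation}

\begin{theorem}[Line formation]\label{thm:lines}
\begin{enumerate}
\item[(a)] The process $(\Lambda(u))_{u\in\R}$ is stationary and ergodic with mean $\frac1{2\pi}$. The process $\cZ$ is translation invariant, and its conditional intensity given $M$ is $\Lambda(\Re\zeta)$.
\item[(b)] For $a<b$, almost surely $\frac1L\cZ([a,b]\times[0,L])\to\int_a^b\Lambda(u)\dd u$ as $L\to\infty$.
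\item[(c)] For every $\omega>0$, almost surely there are $u_k\to\infty$ such that, locally uniformly in $u$,
\[
\Lambda(u_k+u)\longrightarrow\frac{\omega^2}{\pi\cosh^2(2\omega u)} .
\]
\end{enumerate}
\end{theorem}

For large $\omega$, the profile in (c) describes an infinite vertical line of thickness $1/\omega$, carrying $\omega/\pi$ zeros per unit length, between two almost empty strips. Thus $\cZ$ contains arbitrarily sharp lines. For the Ginibre process and the planar Gaussian analytic function, the limit in (b) is a constant multiple of $b-a$, which gives the singularity claimed above. The stripes cross the whole ellipse.

\begin{corollary}\label{cor:strip}
In the setting of Theorem \ref{thm:heat}, let $x$ be uniform on $(\tau-2,2-\tau)$ and independent of $H_n$, and let $c(x)$ be the length of the vertical chord of $\cE_\tau$ through $x$. For $a<b$,
\[
\frac{\ell_n}{c(x)}\,\#\{j:\Re z_j\in x+\ell_n[a,b]\}\Rightarrow\int_a^b\Lambda(u)\dd u ,
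\]
and the limit is not deterministic.
\end{corollary}

\begin{remark}[Idea of proof]
Near a bulk point, $P_{-\tau,n}$ is a Fourier transform of $P_n(x)e^{-nx^2/4}$ through a Gaussian window containing order $\sqrt n$ eigenvalues. The real part of the point fixes the window, and the imaginary part fixes the frequency. We show that the characteristic polynomial, viewed near such a frequency, is a white noise whose variance is the chaos built from its own squared modulus. Different frequencies see independent noises with the same variance, and this produces the stripes.

We first prove this for macroscopic windows and Haar unitary matrices, using the Szeg\H o recursion (Section \ref{sec:coef}). A total variation coupling then identifies a mesoscopic window of a large matrix with a macroscopic window of a smaller one (Section \ref{sec:window}). Wigner matrices are reached through Bourgade's relaxation estimate for gaps \cite{Bo}.

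White noise with chaos variance is known from complex multiplicative chaos \cite{LRV}. The martingale approach to coefficients of $e^G$ is due to Najnudel, Paquette and Simm \cite{NPS}; see \cite{GW} for an arithmetic counterpart. Atherfold and Najnudel \cite{AN} settled the critical case, which covers coefficients of Haar unitary characteristic polynomials of sufficiently sublinear index. We need indices proportional to the dimension, so we prove that step here. The coupling of the recursion with $G$ is taken from \cite{CN}, and a related identification of critical chaos appears in \cite{LNPZ}.
\end{remark}

\subsection{Local limit theorem under repeated differentiation}
For initial roots that are uniform on the unit circle, the zeros of $Q_{t,n}$ are predicted to fill the disk of radius $1-t$, see \cite{HK,Ja,OR}. For a Haar unitary matrix we find the process $\cZ$ again, now with radial stripes.

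\begin{theorem}\label{thm:diff}
Let $P_n$ be the characteristic polynomial of a Haar unitary matrix, let $0<t<1$, and let $r=|z|$ satisfy $0<r<1-t$ and $r\ne1-2t$. With $h:=(1-r)/\sqrt{trn}$, the zeros of $\zeta\mapsto Q_{t,n}(ze^{ih\zeta})$ converge to $\cZ$.
\end{theorem}

The circle $r=1-2t$ corresponds to the middle coefficients of the self-inversive polynomial $P_n$. It plays the role of the real axis in Theorem \ref{thm:heat}.

\begin{problem}
Our results do not cover i.i.d.~roots, Wigner matrices with discrete entries, or real symmetric matrices. For the GOE, the squared characteristic polynomial is a supercritical chaos. We expect that $M$ must then be replaced by an atomic measure, with even more pronounced lines.
\end{problem}

\section{Coefficients of unitary characteristic polynomials}\label{sec:coef}
We write $\lesssim$ for inequalities up to constants, and $o_P,O_P$ for bounds in probability. For a polynomial $A$, let $\|A\|$ be its norm in $L^2(\T,\dd\theta/2\pi)$ and $[z^j]A$ its $j$-th coefficient. Throughout,
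\[
X_N(z):=\det(1-zU_N^*)=\sum_jc_jz^j
\]
for a Haar unitary matrix $U_N$. Recall that $\E|c_j|^2=1$ for $0\le j\le N$.

We need one more fact on the chaos, namely
\begin{equation}\label{eq:half}
\sup_{1/2\le r<1}\E M_r(\T)^{1/2}<\infty .
\end{equation}
Indeed, \cite[Proposition 3.2]{SZ} gives $\E\|\exp\sum_{j\le k}\gamma_jz^j/\sqrt j\|\lesssim k^{1/2}(\log k)^{-1/4}$. Take $k=\lceil(1-r^2)^{-1}\rceil$. Integral means increase with the radius, and by conditional Jensen the modes $j>k$ cost a bounded factor.

\subsection{Recursion formulas}
Let $\eta,a_1,a_2,\dots$ be independent and rotationally invariant, with $|\eta|=1$ and $|a_k|^2\sim\operatorname{Beta}(1,k)$. Thus $\E|a_k|^2=\frac1{k+1}$ and $\E|a_k|^4=\frac2{(k+1)(k+2)}$. Let $\E_k$ be the conditional expectation given $\mathcal F_k:=\sigma(\eta,a_1,\dots,a_k)$. Starting from $A_0=1$ and $B_0=z$, the Szeg\H o recursion is
\begin{equation}\label{eq:szego}
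A_k=A_{k-1}+a_kB_{k-1},\qquad B_k=z(B_{k-1}+\bar a_kA_{k-1}).
\end{equation}
Here $\deg A_k\le k$ and $B_k(z)=z^{k+1}\overline{A_k(1/\bar z)}$, and on $\overline\D$ we have $A_k\ne0$ and $|B_k|\le|A_k|$. By \cite{KN,CN}, we may realize
\begin{equation}\label{eq:XN}
X_N=A_{N-1}+\eta B_{N-1},
\end{equation}
and both $A_N$ and $X_N$ converge locally uniformly in $\D$, in probability, to $A_\infty=e^G$ with $G$ distributed as above.

For $|z|=r<1$, we have the exact formula
\begin{equation}\label{eq:cond}
\E_k|A_\infty(z)|^2=|A_k(z)|^2+\frac{r^2|A_k(z)|^2+|B_k(z)|^2}{(k+2)(1-r^2)} .
\end{equation}
To verify it, note that $\E_{k-1}|A_k|^2=|A_{k-1}|^2+\frac{|B_{k-1}|^2}{k+1}$ and $\E_{k-1}|B_k|^2=r^2\big(|B_{k-1}|^2+\frac{|A_{k-1}|^2}{k+1}\big)$. Hence the right side of \eqref{eq:cond} is a martingale. In particular the martingale $A_k(z)$ is bounded in $L^2$, so that the right side tends to $|A_\infty(z)|^2$ in $L^1$.

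\subsection{Convergence of the coefficients}
Call $(\alpha_1,\dots,\alpha_d)\in(0,1)^d$ \emph{admissible} if the $2d$ numbers $\alpha_p,1-\alpha_p$ are distinct.

\begin{prop}\label{prop:coef}
For $\delta N\le j\le(1-\delta)N$ we have $\E|c_j|\le C_\delta(\log N)^{-1/4}$. If $m_p/N\to\alpha_p$ with $(\alpha_p)$ admissible, then jointly with $G$ and in finite-dimensional distributions,
\[
\big((\log N)^{1/4}c_{m_p+l}\big)_{p\le d,\,l\in\Z}\Rightarrow\big(W_p^\T(e^{-il\theta})\big)_{p\le d,\,l\in\Z},
\]
where, given $G$, the $W_p^\T$ are independent noises with control $M_\T$.
\end{prop}

Put $\beta_k:=\sqrt{\log k}/k$. For a polynomial $g$, write $A^g_{k,j}:=[z^j](gA_k)$, and let $A_{k,j}:=[z^j]A_k$. The proof rests on two lemmas.

\begin{lemma}[Concentration]\label{lem:lln}
We have $\E\|A_k\|\lesssim\beta_k^{-1/2}$. If $k\to\infty$ and $k(1-r^2)\to q\in(0,\infty)$, then for any deterministic, uniformly bounded functions $u_k$,
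\[
\beta_k\int_\T u_k(\theta)\big(|A_\infty|^2-\E_k|A_\infty|^2\big)(re^{i\theta})\,\dd\theta=o_P(1).
\]
\end{lemma}

\begin{lemma}[Frequency profile]\label{lem:profile}
Let $g,\tilde g$ be polynomials, and let $I_k$ be intervals of integers whose endpoints, divided by $k$, converge to those of a bounded interval $I$. In probability,
\[
\beta_k\sum_{j\in I_k}|A^g_{k,j}|^2\to\int|g|^2\dd M_\T\int_{I\cap[0,1]}(1-\xi)\dd\xi,
\qquad
\beta_k\sum_{j\in I_k}A^g_{k,j}\overline{A^{\tilde g}_{k,j+l_k}}\to0\quad\text{if }\frac{l_k}k\to l\ne0 .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:coef}]
In terms of coefficients, \eqref{eq:szego} reads $A_{k,j}=A_{k-1,j}+a_k\overline{A_{k-1,k-j}}$. Let $k_0=\lfloor cN\rfloor$ for a small $c>0$, and put $V:=\|A_{k_0}\|^2/N$ and $e_{k,j}:=\E_{k_0}|A_{k,j}|^2$. Then $e_{k,j}=e_{k-1,j}+e_{k-1,k-j}/(k+1)$. Therefore $d_k:=\max_j(e_{k,j}-e_{k_0,j})$ satisfies
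\[
d_k\le k_0^{-1}\Big(\|A_{k_0}\|^2+\sum_{k_0\le l<k}d_l\Big).
\]
Since $e_{k_0,j}=0$ for $j>k_0$, Gronwall's lemma gives
\begin{equation}\label{eq:ekj}
e_{k,j}\lesssim V\qquad\text{for }k_0\le k\le N,\ j>k_0 .
\end{equation}
By Lemma \ref{lem:lln}, $\E\sqrt V\lesssim(\log N)^{-1/4}$. The moment bound follows, because by \eqref{eq:XN}
\begin{equation}\label{eq:cj}
c_j=A_{N-1,j}+\eta\overline{A_{N-1,N-j}} .
\end{equation}

Now assume only that the $\alpha_p\in(0,1)$ are distinct. For polynomials $g_p=\sum_lg_{p,l}z^l$, consider
\[
S:=\sum_{p,l}\overline{g_{p,l}}A_{N-1,m_p+l}=\sum_{k<N}a_k\sum_p\overline{A^{g_p}_{k-1,k-m_p}} .
\]
The $p$-th summand vanishes for $k<m_p$. Take $c,\varepsilon<\frac13\min_p\alpha_p$, let $k'$ be the largest multiple of $\lfloor\varepsilon N\rfloor$ that is smaller than $k$, and set
\[
S_\varepsilon:=\sum_{k<N}a_k\bar b_k,\qquad b_k:=\sum_pA^{g_p}_{k',k-m_p} .
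\]
For $0\le j\le k-m_p$, the bound \eqref{eq:ekj} yields
\[
\E_{k_0}|A_{k-1,j}-A_{k',j}|^2=\sum_{k'<l<k}\frac{e_{l-1,l-j}}{l+1}\lesssim\varepsilon V,
\]
because $l-j\ge m_p-\varepsilon N>k_0$. Hence $\E_{k_0}|S-S_\varepsilon|^2\lesssim\varepsilon V$, and $(\log N)^{1/4}\E|S-S_\varepsilon|\lesssim\sqrt\varepsilon$.

For fixed $\varepsilon$, the index $k'$ takes boundedly many values. Lemma \ref{lem:profile} removes the cross terms and gives, with $v':=\varepsilon\lfloor v/\varepsilon\rfloor$,
\[
\sqrt{\log N}\sum_{k<N}\frac{|b_k|^2}{k+1}\longrightarrow\sum_p\int|g_p|^2\dd M_\T\int_{\alpha_p}^1\Big(1-\frac{v-\alpha_p}{v'}\Big)\frac{\dd v}v
\]
in probability. Applied to short intervals, it also gives $\beta_N\max_k|b_k|^2=o_P(1)$. Since $\E|a_k|^4\lesssim k^{-2}$, the conditional Lyapunov condition follows. The filtration does not depend on $N$, and $\E a_k^2=0$. By the martingale central limit theorem \cite[Corollary 3.1]{HaHe}, $(\log N)^{1/4}\Re S_\varepsilon$ therefore converges stably to a mixed Gaussian with half the above variance.

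As $\varepsilon\to0$, the last integral tends to $\int_{\alpha_p}^1\alpha_pv^{-2}\dd v=1-\alpha_p$. By the Cram\'er--Wold device, $(\log N)^{1/4}A_{N-1,m_p+l}$ converges jointly and stably to $\sqrt{1-\alpha_p}\,W_p^\T(e^{-il\theta})$. Negative $l$ are included by shifting $m_p$. For admissible $(\alpha_p)$, apply this to the $2d$ sequences $m_p$ and $N-m_p$. The two terms of \eqref{eq:cj} then give conditionally independent noises with controls $(1-\alpha_p)M_\T$ and $\alpha_pM_\T$, whose sum has control $M_\T$.
\end{proof}

\subsection{Proofs of the Lemmas}
\begin{proof}[Proof of Lemma \ref{lem:lln}]
Constants may depend on $q$. With $z=re^{i\theta}$ and an integer $L$, put
\[
\nu_k(\dd\theta):=\beta_k|A_k(z)|^2\frac{\dd\theta}{2\pi},\qquad Y(\theta):=\Big|\frac{A_\infty(z)}{A_k(z)}\Big|^2,\qquad Y_L(\theta):=\Big|\frac{A_{Lk}(z)}{A_k(z)}\Big|^2 .
\]

\emph{Step 1: Moments.} For $j\ge k$, let $x_j:=\E_k|A_j/A_k|^4$ and $y_j:=\E_k|B_j/A_k|^4$. Rotational invariance and $|B_j|\le|A_j|$ give
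\[
x_{j-1}\le x_j\le x_{j-1}+\tfrac5j\sqrt{x_{j-1}y_{j-1}},\qquad y_j\le r^4\big(y_{j-1}+\tfrac5jx_{j-1}\big).
\]
Iterating the second inequality and using $\frac1l\le\frac1j(1+\frac{j-l}k)$ for $k\le l\le j$, we find
\[
y_j\le x_j\Big(r^{4(j-k)}+5\sum_{k<l\le j}\frac{r^{4(j-l)}}l\Big)\lesssim\frac kj\,x_j .
\]
Thus $x_{j+1}\le x_j(1+Ck^{1/2}j^{-3/2})$, and $x_j\lesssim1$. Also, $\E_k|A_\infty-A_{Lk}|^2\le|A_k|^2\sum_{j\ge Lk}\sqrt{y_j}/j\lesssim L^{-1/2}|A_k|^2$. Altogether,
\begin{equation}\label{eq:Y}
\E_kY\ge1,\qquad\E_kY^2+\E_kY_L^2\lesssim1,\qquad\E_k|Y-Y_L|\lesssim L^{-1/4}.
\end{equation}

\emph{Step 2: The measure $\nu_k$ is spread out.} Let $\nu^*(\delta)$ denote the largest mass that a measure $\nu$ gives to an arc of length $2\delta\le2\pi$. Choose an $\mathcal F_k$-measurable maximizing arc $I$ for $\nu_k$. By \eqref{eq:Y} and the Paley--Zygmund inequality, $\int_IY\dd\nu_k\ge\nu_k(I)/2$ with conditional probability bounded below. Since $Y\nu_k=(q^{-1}+o(1))M_r$, for large $k$ we get
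\[
\P(\nu_k^*(\delta)>\lambda)\lesssim\P(M_r^*(\delta)>q\lambda/3)\qquad\text{for all }\lambda>0 .
\]
For $\delta=\pi$, this and \eqref{eq:half} give $\E\nu_k(\T)^{1/2}\lesssim1$. The first claim follows from $\beta_k\|A_k\|^2\le r^{-2k}\nu_k(\T)$. Since $M_\T$ has no atoms, we also obtain $\nu_k^*(\delta)\to0$ in probability, as $k\to\infty$ and then $\delta\to0$.

\emph{Step 3: Decorrelation.} Fix $L$ and $\delta$, and let $\theta,\theta'$ have distance at least $\delta$ on $\T$. The vector $v_j:=(A_j,z^{k-j}B_j)^{\mathsf T}/A_k$ satisfies
\[
v_{j+1}=\begin{pmatrix}1&a_{j+1}z^{j-k}\\ \bar a_{j+1}z^{k-j}&1\end{pmatrix}v_j .
\]
Let $v_j'$ be the same vector at $re^{i\theta'}$, and put $\mathbf t_j:=\E_k[v_j\otimes\bar v_j\otimes v_j'\otimes\bar v_j']$. For $k\le j<Lk$, expanding gives
\[
\mathbf t_{j+1}=\Big(1+\frac{D_j+O_j}{j+2}+O(k^{-2})\Big)\mathbf t_j
\]
with bounded deterministic matrices $D_j,O_j$. Here $D_j$ collects the pairings of $a_{j+1}$ with $\bar a_{j+1}$ at the same point, and $O_j$ those at different points. Each entry of $O_j$ is a sum of terms $e^{\pm i(j-k)(\theta-\theta')}r^{b(j-k)}$ with $b\in\{-2,0,2\}$. Both $\mathbf t_j$ and $r^{b(j-k)}$ are bounded with increments $O(1/k)$. By summation by parts, all partial sums of $O_j\mathbf t_j/(j+2)$ are $O(1/(\delta k))$.

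The product $\E_k[v_j\otimes\bar v_j]\otimes\E_k[v_j'\otimes\bar v_j']$ has the same initial value and obeys a recursion of the same form without $O_j$. By Gronwall's lemma, the conditional covariance of $Y_L(\theta)$ and $Y_L(\theta')$ is at most $C_L/(\delta k)$ in absolute value.

Consequently, the conditional variance of $\int u_kY_L\dd\nu_k$ is at most
\[
C\nu_k(\T)\nu_k^*(\delta)+C_L\nu_k(\T)^2/(\delta k).
\]
By Step 2, $\int u_k(Y_L-\E_kY_L)\dd\nu_k=o_P(1)$. Let $L\to\infty$ and use \eqref{eq:Y}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:profile}]
We treat both claims together. In the first, set $l_k=0$, $\tilde g=g$ and $m:=\int|g|^2\dd M_\T$. In the second, set $m:=0$. The complex measures
\[
\omega_k:=\beta_k\sum_jA^g_{k,j}\overline{A^{\tilde g}_{k,j+l_k}}\;\delta_{(j+l_k/2)/k}
\]
are supported in $[0,2]$ for large $k$, and their total variations are tight by Lemma \ref{lem:lln}. Let $u_k(\theta):=e^{il_k\theta}g(e^{i\theta})\overline{\tilde g(e^{i\theta})}$. For real $q$ and $r=e^{-q/(2k)}$, Parseval's identity gives
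\[
w_k(q):=\int e^{-q\xi}\omega_k(\dd\xi)=\beta_k\int u_k(\theta)|A_k(re^{i\theta})|^2\frac{\dd\theta}{2\pi}+o_P(1).
\]

For $q>0$, we evaluate $J_k:=\beta_k\int u_k|A_\infty(re^{i\theta})|^2\frac{\dd\theta}{2\pi}$ in two ways. First, Lemma \ref{lem:lln}, formula \eqref{eq:cond} and $|B_k(re^{i\theta})|=r^{k+1}|A_k(e^{i\theta}/r)|$ show that
\[
qJ_k=(1+q)w_k(q)+e^{-q}w_k(-q)+o_P(1).
\]
Second, $qJ_k\to m$ in probability. For $l_k=0$ this is \eqref{eq:Mr}. For $l\ne0$, apply Lemma \ref{lem:lln} at the index $k_1=\lfloor|l|k/2\rfloor$. By \eqref{eq:cond}, $\E_{k_1}|A_\infty(re^{i\theta})|^2$ is a trigonometric polynomial of degree at most $k_1$, so its integral against $u_k$ vanishes for large $k$.

For any subsequential limit in law of $(\omega_k,m)$, the Laplace transform $w$ is thus an entire function satisfying the self-consistent equation
\[
(1+q)w(q)+e^{-q}w(-q)=m ,
\]
first for rational $q>0$ and then for all $q\in\C$. Combining the equations at $q$ and $-q$, we obtain
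\[
w(q)=m\,\frac{e^{-q}-1+q}{q^2}=m\int_0^1e^{-q\xi}(1-\xi)\dd\xi .
\]
Hence $\omega_k\to m(1-\xi)\mathbf 1_{[0,1]}\dd\xi$ weakly in probability, which proves the first claim. In the second case, the first claim and Cauchy--Schwarz show that $|\omega_k|$ has small mass on short intervals. So we may again pass from continuous test functions to intervals.
\end{proof}

\section{Mesoscopic windows}\label{sec:window}
\subsection{Convergence to white noise}
Let $N=TK$, where $T$ and $K$ are large real numbers, and define the entire function
\[
\Psi(s):=X_N(e^{2\pi is/T})/X_N(e^{-2\pi/T}).
\]
Its zeros form a stationary $T$-periodic process $\cX_{N,K}$ on $\R$ of intensity $K$. Let $\mathcal B$ be the closure of $C_c^\infty(\R)$ in the norm $\|g\|_*:=\sup_se^{|s|}(|g|+|g'|+|g''|)$. For $g\in\mathcal B$ and $0<\alpha<1$, set
\[
\cW^\alpha(g):=\frac{(\log K)^{1/4}}\pi\int_\R\Psi(s)e^{-2\pi i\alpha Ks}g(s)\dd s .
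\]

\begin{prop}\label{prop:window}
Let $K\to\infty$ and $T\to\infty$, and let $(\alpha_1,\dots,\alpha_d)$ converge to an admissible vector. Then the norms of the functionals $\cW^{\alpha_p}$ on $\mathcal B$ are tight. In finite-dimensional distributions, $(\cW^{\alpha_p})_p$ converges to noises $(W_p)_p$ with control $M$ that are independent given $M$.
\end{prop}

We will apply it in the following form.

\begin{corollary}\label{cor:zeros}
In this setting, suppose that random entire functions satisfy $f_{n,p}(\zeta)=\cW^{\alpha_p}(g_{n,p,\zeta})+o_P(1)$, where the possibly random $g_{n,p,\zeta}\in\mathcal B$ obey
\[
\|g_{n,p,\zeta}-e^{ib_ps^2+\zeta s-s^2/2}\|_*=o_P(1)
\]
for some constants $b_p\in\R$. Assume that both errors are locally uniform in $\zeta$. Then the zeros of $f_{n,1},\dots,f_{n,d}$ converge jointly to copies of $\cZ$ with the same $M$, independent given $M$.
\end{corollary}
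\begin{proof}
Tightness of the norms allows us to replace $g_{n,p,\zeta}$ by its limit. It also gives tightness of the entire functions, by Montel's theorem. Multiplication by $e^{ib_ps^2}$ preserves the conditional law of $W_p$, so the limits are copies of $f$. As $f\not\equiv0$ almost surely, Hurwitz's theorem applies.
\end{proof}

Three lemmas enter the proof of Proposition \ref{prop:window}. Let $\rho$ and $F$ be the density and distribution function of the semicircle law on $[-2,2]$. Fix a smooth $0\le\chi\le1$, supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. For a point configuration $\cX$ on $\R$, define
\[
\Psi^R[\cX](s):=\exp\int\chi(v/R)\log\frac{s-v}{i-v}\,\big(\cX(\dd v)-K\dd v\big),\qquad\Im s>0 .
\]
This function depends only on $\cX\cap[-2R,2R]$, and it continues holomorphically to $|s|<R$.

\begin{lemma}[Conformal covariance]\label{lem:mobius}
For an automorphism $\phi$ of $\D$, the field $G\circ\phi-G(\phi(0))$ has the law of $G$. Its chaos $M_\T^\phi$ satisfies $|e^{-G(\phi(0))}|^2M_\T=\phi_\#(|\phi'|^2M_\T^\phi)$ almost surely.
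\end{lemma}

\begin{lemma}[Comparison]\label{lem:tv}
The total variation distance on $[-\ell,\ell]$ from the sine process of intensity one is
\begin{enumerate}
\item[(a)] $O((\ell/N)^{1/2})$ for the zeros of $u\mapsto X_N(e^{2\pi iu/N})$, if $\ell\le N/4$;
\item[(b)] $O((\ell^{3/2}/n)^{1/2})$ for the points $n(F(\mu_j)-F(x_0))$, where $\mu_j$ are the GUE eigenvalues, $x_0\in(-2,2)$ is fixed and $1\le\ell\le n^{2/3}$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Locality]\label{lem:local}
If $1\le L\le R/4$ and $8R\le T$, then $\Psi=\Psi^R[\cX_{N,K}]\,e^E$ with $E$ holomorphic in $|s|<R$, and $\E\sup_{|s|\le L}|E(s)|^2\lesssim L^2/R^2$.
\end{lemma}

We also use the monotonicity in the strong Szeg\H o theorem \cite[Chapters 2 and 6]{Si}. It states that $\E e^{\operatorname{Tr}u(U_N)}\le\exp\sum_{l\ge1}l|\hat u_l|^2$ for smooth real $u$ of mean zero. For $z,w\in\D$, this gives
\[
\E\Big|\frac{X_N(z)}{X_N(w)}\Big|\le\Big(1+\frac{|z-w|^2}{(1-|z|^2)(1-|w|^2)}\Big)^{1/4}.
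\]
In particular,
\begin{equation}\label{eq:moment}
\E|X_N(e^{-2\pi/T})|^{-1}\lesssim T^{1/4},\qquad\E|\Psi(x+iy)|\lesssim\Big(\frac{1+x^2}y\Big)^{1/4}\quad(0<y\le1).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:window}]
All bounds below are uniform in large $K,T$ and in $\alpha$ from a compact subset of $(0,1)$. Put $r=e^{-2\pi/T}$ and $m=\lfloor\alpha N\rfloor$. For $g$ supported in $(-T/2,T/2)$,
\begin{equation}\label{eq:Wcoef}
\cW^\alpha(g)=\frac{T(\log K)^{1/4}}{\pi X_N(r)}\sum_lc_{m+l}\int_{-\pi}^\pi e^{il\theta}e^{i(m-\alpha N)\theta}g\Big(\frac{T\theta}{2\pi}\Big)\frac{\dd\theta}{2\pi}.
\end{equation}
The integrals are $O(T^2\|g\|_{C^2}(1+|l|)^{-2})$. Proposition \ref{prop:coef} and $\E|c_j|\le1$ imply
\begin{equation}\label{eq:cl}
(\log N)^{1/4}\E|c_{m+l}|\lesssim(1+|l|)^{1/2}.
\end{equation}

\emph{Step 1: Reduction to a smaller matrix.} For large $R$ with $R^2\le T$, let $\tilde N=\lceil R^2K\rceil$, and mark the objects belonging to $(\tilde N,K)$ with a tilde. By Lemma \ref{lem:tv}(a), the two point processes can be coupled to agree on $[-2R,2R]$ with probability $1-O(R^{-1/2})$. By Lemma \ref{lem:local}, for $1\le L\le R/4$ we then have, with probability $1-O(R^{-1/2})$,
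\begin{equation}\label{eq:couple}
\Psi=\tilde\Psi e^E,\qquad\sup_{|s|\le L}|E(s)|\le LR^{-1/2}
\end{equation}
for a holomorphic function $E$.

\emph{Step 2: Tightness.} Let $\Gamma_j$ be the supremum of $|\cW^\alpha(g)|$ over $g\in C_c^2(j-1,j+1)$ with $\|g\|_{C^2}\le1$. By \eqref{eq:moment}--\eqref{eq:cl} and Cauchy--Schwarz, $\E\Gamma_0^{1/2}\lesssim T^2$. If $T\ge R^2$, then \eqref{eq:couple} with $L=3$ and Cauchy's estimates give $\Gamma_0\lesssim\tilde\Gamma_0$. Whether or not $T\ge R^2$, it follows that
\[
\P(\Gamma_0>\lambda)\lesssim R^{-1/2}+R^4\lambda^{-1/2}.
\]
The choice $R=\lambda^{1/9}$ yields $\P(\Gamma_0>\lambda)\lesssim\lambda^{-1/18}$. By rotational invariance, $\Psi(\cdot+j)/\Psi(j+i)$ has the law of $\Psi$, so $\Gamma_j/|\Psi(j+i)|$ has the law of $\Gamma_0$. With \eqref{eq:moment} and a union bound, $\sum_{j\in\Z}e^{-|j|}\Gamma_j$ is tight. A partition of unity now shows that $\|\cW^\alpha\|$ is tight, uniformly in $K$ and $T$.

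\emph{Step 3: The limit.} By Step 2, it suffices to consider $g\in C_c^\infty$. By \eqref{eq:couple} and the uniform tightness,
\[
\cW^\alpha(g)-\tilde\cW^\alpha(g)=\tilde\cW^\alpha((e^E-1)g)
\]
tends to zero in probability, as $K,T\to\infty$ and then $R\to\infty$.

For fixed $R$, we have $\tilde N/K\to S:=R^2$. Pass to a subsequence along which the fractional parts of $\alpha_p\tilde N$ converge. Apply Proposition \ref{prop:coef} to \eqref{eq:Wcoef}, truncating the series by \eqref{eq:cl}. Unimodular factors do not change the conditional law of a noise. Hence the $\tilde\cW^{\alpha_p}$ converge to conditionally independent noises with control
\[
M^{(S)}:=\frac{S^2}{\pi^2}\,|e^{-G(r)}|^2\,\Big(\theta\mapsto\frac{S\theta}{2\pi}\Big)_\#M_\T,\qquad r=e^{-2\pi/S}.
\]

Finally, use Lemma \ref{lem:mobius} with $\phi(z)=\frac{z+r}{1+rz}$. The map
\[
s_S(\theta):=\frac S{2\pi}\arg\phi(e^{i\theta})=\frac S\pi\arctan\Big(\tanh\frac\pi S\,\tan\frac\theta2\Big)
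\]
satisfies $S|\phi'|/\pi=2s_S'$. So $M^{(S)}$ has the law of $(s_S)_\#\big((2s_S')^2M_\T\big)$. As $S\to\infty$, we have $s_S\to\tan\frac\theta2$ in $C^1_{\rm loc}(-\pi,\pi)$, and these measures converge vaguely to \eqref{eq:M}.
\end{proof}

\subsection{Proofs of the Lemmas}
\begin{proof}[Proof of Lemma \ref{lem:mobius}]
The equality in law follows from $\E G(z)\overline{G(w)}=-\log(1-z\bar w)$. Let $\mathcal L$ be Lebesgue measure on $\C$. For $H\in C_c(\overline\D\times(0,\infty))$, polar coordinates and \eqref{eq:Mr} give, in probability as $\varepsilon\to0$,
\[
\frac{\sqrt{\log(1/\varepsilon)}}\pi\int_\D H\Big(z,\frac{1-|z|^2}\varepsilon\Big)|e^{G(z)}|^2\dd\mathcal L(z)\to\iint H(e^{i\theta},y)\,M_\T(\dd\theta)\frac{\dd y}y .
\]
The integration over $y$ is justified by domination, since integral means increase with the radius. Substitute $z\mapsto\phi(z)$ on the left, use $1-|\phi(z)|^2=|\phi'(z)|(1-|z|^2)$, and apply the same limit to $G\circ\phi-G(\phi(0))$. The Jacobian is $|\phi'|^2$ and $\dd y/y$ is scale invariant, which proves the claim.
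\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tv}]
Determinantal processes on an interval $I$ with Hermitian trace class kernels $0\le\sK,\tilde\sK\le1$ satisfy
\begin{equation}\label{eq:PS}
d_{\rm TV}^2\le2\|\sK-\tilde\sK\|_1 .
\end{equation}
This follows from the doubling argument of Powers and St\o rmer \cite{PS}, which we recall; see also \cite{Ba}. By the Bernoulli mixture representation \cite[Theorem 4.5.3]{HKPV}, we may truncate the spectra and assume that both operators live on a subspace $\mathcal V$ of finite dimension. The isometry $J=(\sqrt\sK,\sqrt{1-\sK}):\mathcal V\to L^2(I)\oplus L^2(I)$ defines a projection process on two copies of $I$. Its restriction to the first copy has kernel $\sK$, and its density is the squared modulus of a normalized Slater determinant. The Slater determinants for $J$ and $\tilde J$ have inner product $\det J^*\tilde J$. Hence
\[
d_{\rm TV}^2\le1-|\det J^*\tilde J|^2\le\|(1-JJ^*)\tilde J\|_{\rm HS}^2\le\|J-\tilde J\|_{\rm HS}^2 .
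\]
Now \eqref{eq:PS} follows from the inequality $\|\sqrt A-\sqrt B\|_{\rm HS}^2\le\|A-B\|_1$ of \cite{PS}.

Let $D(u,v)$ be the difference between the kernel in question and the sine kernel. In case (a), the kernel is $\frac{\sin\pi(u-v)}{N\sin(\pi(u-v)/N)}$. So $D=N^{-1}\sin(\pi(u-v))\,b(\frac{u-v}N)$ on $[-\ell,\ell]^2$, for a fixed $b\in C_c^\infty$. Fourier inversion of $b$ represents $D$ as an integral of rank one operators, and gives $\|D\|_1\lesssim\ell/N$.

In case (b), write $x=2\cos\varphi$. The orthonormal Hermite functions for the weight $e^{-nx^2/2}$ have the Plancherel--Rotach asymptotics \cite{DKMVZ}
\[
\psi_n(x),\ \psi_{n-1}(x)=(\pi\sin\varphi)^{-1/2}\cos\big(n\pi(1-F(x))\pm\tfrac\varphi2-\tfrac\pi4\big)+O(1/n),
\]
uniformly for complex $x$ within $O(1/n)$ of a compact subset of $(-2,2)$. If $u,v$ are the unfolded coordinates of $x,y$, then
\[
\psi_n(x)\psi_{n-1}(y)-\psi_{n-1}(x)\psi_n(y)=\tfrac1\pi\sin\pi(u-v)+O(|x-y|+1/n).
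\]
The Christoffel--Darboux formula gives $D=O(1/n)$ for $|u-v|\ge1$ and bounded imaginary parts. Since $D$ is holomorphic, the maximum principle and Cauchy's estimate give $|D|+|\partial_uD|\lesssim1/n$ on all of $[-\ell,\ell]^2$. With the Neumann Laplacian on $[-\ell,\ell]$, we conclude that
\[
\|D\|_1\le\|(1-\partial_u^2)^{-1/2}\|_{\rm HS}\,\|(1-\partial_u^2)^{1/2}D\|_{\rm HS}\lesssim\ell^{1/2}\cdot\ell/n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Both functions have the same zeros in $|s|<R$ and equal $1$ at $s=i$, so we may take $E(i)=0$. Logarithmic differentiation gives
\[
E'(s)=\int_{-T/2}^{T/2}k_s(v)\big(\cX_{N,K}(\dd v)-K\dd v\big),\qquad k_s(v):=\frac\pi T\cot\frac{\pi(s-v)}T-\frac{\chi(v/R)}{s-v}.
\]
For $|s|\le R/2$, the function $k_s$ extends smoothly and periodically, with $|k_s|\lesssim(R+|v|)^{-1}$ and $|k_s'|\lesssim(R+|v|)^{-2}$ on $[-T/2,T/2]$. The variance formula for unitary linear statistics \cite{DE} yields
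\[
\E|E'(s)|^2=\sum_l\min(|l|,N)|\hat k_s(l)|^2\lesssim\|k_s\|_{L^2}\|k_s'\|_{L^2}\lesssim R^{-2}.
\]
By subharmonicity, $\E\sup_{|s|\le R/4}|E'|^2\lesssim R^{-2}$. Integrate from $i$.
\end{proof}

\section{Heat flow}
We now prove Theorem \ref{thm:heat}. Fix points $x+iy_p$ as in its statement, and put
\[
x_0:=\frac{2x}{2-\tau},\quad\kappa:=\frac1\tau-\frac12,\quad h:=\frac1{\sqrt{\kappa n}},\quad K:=nh\rho(x_0),\quad\omega_p:=\frac{y_p}{\tau\rho(x_0)},\quad\alpha_p:=\frac12-\frac{\omega_p}{2\pi}.
\]
The condition $x+iy_p\in\cE_\tau$ says precisely that $|x_0|<2$ and $|\omega_p|<\pi$. Hence $(\alpha_p)$ is admissible. We take $N=n$, so that both $K$ and $T=n/K$ have order $\sqrt n$. Finally, let
\[
\varepsilon:=\tfrac1{100},\qquad L:=n^\varepsilon,\qquad R:=n^{4\varepsilon}.
\]

\subsection{Coupling with a unitary matrix}
Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $H_n$. We use two known results, each of which holds with probability tending to one. The first is rigidity \cite{EYY}: the spectrum lies in $[-3,3]$, and
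\begin{equation}\label{eq:rigid}
\sup_y|\#\{k:\lambda_k\le y\}-nF(y)|\le n^\varepsilon .
\end{equation}
The second is due to Bourgade \cite[Section 3 and Lemma 4.1]{Bo}. For fixed $\delta>0$, there is a coupling with ordered GUE eigenvalues $\mu_k$ such that
\begin{equation}\label{eq:gaps}
|(\lambda_{k+1}-\lambda_k)-(\mu_{k+1}-\mu_k)|\le n^{-2+\varepsilon}\qquad\text{for all }\delta n\le k\le(1-\delta)n .
\end{equation}
In detail, the reverse heat flow puts $H_n$ within total variation $o(1)$ of a Wigner matrix evolved by Dyson Brownian motion for time $t_0=n^{-\varepsilon/2}$. The bulk gaps of the latter are coupled to GUE gaps with error $n^{o(1)}/(n^2t_0)$. This is our only use of smoothness, and for the GUE it is not needed.

We work on the event where \eqref{eq:gaps} holds and both spectra are rigid. Let $k_0=\lfloor nF(x_0)\rfloor$ and $\Delta:=(\lambda_{k_0}-\mu_{k_0})/h=O(n^{-1/2+\varepsilon})$. Unfold the two spectra by
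\[
v_k:=\frac nK(F(\lambda_k)-F(x_0))-\Delta,\qquad w_k:=\frac nK(F(\mu_k)-F(x_0)).
\]
For $|k-k_0|\le4RK$, summing \eqref{eq:gaps} gives $\lambda_k-\mu_k=h\Delta+O(n^{-3/2+5\varepsilon})$. On this range $\rho=\rho(x_0)+O(Rh)$, so
\begin{equation}\label{eq:vw}
|v_k-w_k|\lesssim n^{-1+5\varepsilon}.
\end{equation}
Put $\cX:=\{v_k\}$ and $\cY:=\cX_{n,K}$. Since $(RK)^{3/2}=o(n)$, Lemma \ref{lem:tv} allows us to assume in addition that $\cY$ coincides with $\{w_k\}$ on $[-3R,3R]$.

\subsection{The local limit}
\begin{proof}[Proof of Theorem \ref{thm:heat}]
All estimates are locally uniform in $\zeta$.

\emph{Step 1: A windowed Fourier transform.} For every $z\in\C$,
\[
P_{-\tau,n}(z)=\sqrt{\frac n{2\pi\tau}}\int_\R P_n(w)e^{-n(w-z)^2/(2\tau)}\dd w .
\]
Insert $z=x+iy_p+\ell_n\zeta$ and $w=x_0+hs$, and note that $x=\tau\kappa x_0$ and $\ell_n=\tau/(nh)$. Up to a zero-free entire factor in $\zeta$, we obtain
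\begin{equation}\label{eq:I}
I_p(\zeta):=\int_\R\Phi(s)\,e^{i\omega_pK(s-\Delta)+\zeta s-s^2/2}\dd s,\qquad\Phi(s):=C_n^{-1}P_n(w)e^{-nw^2/4},
\end{equation}
where $C_n\ne0$ is a random constant which we now choose.

\emph{Step 2: Removing distant eigenvalues.} Define
\begin{equation}\label{eq:sigma}
\sigma(s):=\frac nK\big(F(x_0+hs)-F(x_0)\big)-\Delta=s-\Delta+\frac{\rho'(x_0)}{2\rho(x_0)}hs^2+O(h^2|s|^3).
\end{equation}
This map is conformal on $|s|<c/h$. Denote its inverse by $s(\sigma)$, and let $s_*:=s(i)$. Let $\mathcal D$ be the signed measure $\sum_k\delta_{\lambda_k}-n\rho$, written in the coordinate $s$. Near the origin, $\sigma$ maps $\mathcal D$ to $\cX-K\dd v$. For $w$ in the upper half-plane near $x_0$,
\[
\int\log(w-y)\rho(y)\dd y=\frac{w^2}4-\frac12+i\pi(1-F(w)).
\]
We can therefore choose $C_n$ such that
\begin{equation}\label{eq:Phi}
\Phi(s)=e^{-i\pi K\sigma}\exp\int\log\frac{s-y}{s_*-y}\,\mathcal D(\dd y)=e^{-i\pi K\sigma}\,\Psi^R[\cX](\sigma)\,e^{E_1(\sigma)},\qquad\sigma=\sigma(s).
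\end{equation}
Here $E_1(i)=0$ and, with $\chi=\chi(\sigma(y)/R)$,
\[
E_1'(\sigma)=\int\Big[(1-\chi)\frac{s'(\sigma)}{s(\sigma)-y}+\chi\,\partial_\sigma\log\frac{s(\sigma)-y}{\sigma-\sigma(y)}\Big]\mathcal D(\dd y).
\]
The last derivative equals $h\,b(hs,hy)$ for a fixed function $b$ that is holomorphic near $(0,0)$. For complex $|\sigma|\le4L$, the bracket thus has total variation $O(1/R)$ in $y$. Integration by parts and \eqref{eq:rigid} give $|E_1|\lesssim Ln^\varepsilon/R=n^{-2\varepsilon}$ on this disk.

\emph{Step 3: Truncation.} We claim the rough bounds
\begin{equation}\label{eq:rough}
|\Phi(s)|+|\Psi^R[\cX](\sigma)|+|\Psi^R[\cY](\sigma)|\le e^{Cn^\varepsilon\log n}
\end{equation}
for $s\in\R$, $|\Re\sigma|\le2L$ and $0\le\Im\sigma\le1/K$. For real $w$, we have $|P_n(w)|\le|P_n(w+i/n)|$, and the logarithmic potential of $\rho$ at $w+i/n$ is at most $w^2/4-1/2+C/n$. By \eqref{eq:rigid}, the potential of $\sum_k\delta_{\lambda_k}-n\rho$ is $O(n^\varepsilon\log n)$ at all heights $\ge1/n$. This includes the point $x_0+hs_*$, so $\log|C_n|=-n/2+O(n^\varepsilon\log n)$, and the bound on $\Phi$ follows. The argument for $\Psi^R$ is the same: raising $\sigma$ to height $1/K$ increases each $|\sigma-v|$ and changes the real part of the deterministic integral by $O(1)$.

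Since $L^2=n^{2\varepsilon}$, the Gaussian factor dominates \eqref{eq:rough} outside $[-L,L]$. From \eqref{eq:I} and \eqref{eq:Phi},
\begin{equation}\label{eq:Itrunc}
I_p(\zeta)=\int_{-L}^L\Psi^R[\cX](\sigma)e^{-2\pi i\alpha_pK\sigma}g_{p,\zeta}(\sigma)\dd\sigma+O(e^{-cL^2}),
\end{equation}
where $g_{p,\zeta}(\sigma):=s'(\sigma)\exp\big(E_1+i\omega_pK(s-\Delta-\sigma)+\zeta s-s^2/2\big)$. By \eqref{eq:sigma} and $Kh=\rho(x_0)/\kappa$,
\begin{equation}\label{eq:g}
g_{p,\zeta}(\sigma)=\exp\big(ib_p\sigma^2+\zeta\sigma-\sigma^2/2+o(1)\big),\qquad b_p:=-\frac{\omega_p\rho'(x_0)}{2\kappa}.
\end{equation}
The error is holomorphic and uniformly small on $|\sigma|\le4L$.

\emph{Step 4: Exchanging the spectra.} Let $\Im\sigma=1/K$ and $|\Re\sigma|\le L$. The $v$-derivative of $\chi(v/R)\log\frac{\sigma-v}{i-v}$ is $O(1+|\sigma-v|^{-1})$. By rigidity, the sum of this bound over the points $w_k\in[-3R,3R]$ is $O(RK)$. The displacements \eqref{eq:vw} are much smaller than $1/K$, and so
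\[
\Psi^R[\cX](\sigma)=\Psi^R[\cY](\sigma)\big(1+O(n^{-1/2+9\varepsilon})\big).
\]
By Lemma \ref{lem:local}, $\Psi^R[\cY]=\Psi e^{-E}$ with $\sup_{|\sigma|\le4L}|E|=o_P(1)$.

Now move the contour in \eqref{eq:Itrunc} to height $1/K$, exchange $\cX$ for $\cY$, and move it back. The vertical sides cost $O(e^{-cL^2})$ by \eqref{eq:rough}. By \eqref{eq:moment}, the exchange costs
\[
O_P(n^{-1/2+9\varepsilon})\int_\R|\Psi(\sigma+i/K)|e^{-\sigma^2/4}\dd\sigma=O_P(n^{-1/2+9\varepsilon}K^{1/4})=O_P(n^{-1/4}).
\]
Finally, replace the sharp cutoff by $\chi(\sigma/L)$, using \eqref{eq:rough} once more. We arrive at
\[
\pi^{-1}(\log K)^{1/4}I_p(\zeta)=\cW^{\alpha_p}\big(\chi(\cdot/L)\,e^{-E}g_{p,\zeta}\big)+o_P(1).
\]
By \eqref{eq:g} and Cauchy's estimates, these test functions satisfy the hypothesis of Corollary \ref{cor:zeros}. This proves the theorem.
\end{proof}

\section{Repeated differentiation}
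\begin{proof}[Proof of Theorem \ref{thm:diff}]
By rotational invariance, assume $z=r$. The polynomial $P_n$ is a multiple of $X_n$. With $k=\lfloor tn\rfloor$ and $T=2\pi/h$, Cauchy's formula shows that, for bounded $\zeta$ and large $n$, $Q_{t,n}(re^{ih\zeta})$ is a constant multiple of
\[
\int_{-T/2}^{T/2}\Psi(s)\,e^{-ikhs}\big(1-re^{ih(\zeta-s)}\big)^{-k-1}\dd s .
\]
Put $K=n/T$, $L=n^{1/100}$, $\gamma=(k+1)r/(1-r)$ and $\alpha=(k+\gamma)/n$. Then $\alpha\to t/(1-r)\in(0,1)\setminus\{\frac12\}$. After removing a zero-free factor, the integral becomes $\int_{-T/2}^{T/2}\Psi(s)e^{-2\pi i\alpha Ks}g_\zeta(s)\dd s$ with
\[
g_\zeta(s):=e^{\zeta^2/2-i\gamma h(\zeta-s)}\Big(\frac{1-r}{1-re^{ih(\zeta-s)}}\Big)^{k+1}.
\]
We have $\log\frac{1-r}{1-re^v}=\frac{rv}{1-r}+\frac{rv^2}{2(1-r)^2}+O(|v|^3)$. By the choice of $h$, it follows that $g_\zeta(s)=\exp(\zeta s-s^2/2+o(1))$, uniformly for complex $|s|\le4L$ and bounded $\zeta$.

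For real $s$, the modulus $|g_\zeta(s)|$ decreases with the distance from $s$ to $\Re\zeta$ modulo $T$. Hence it is $O(e^{-cL^2})$ for $L\le|s|\le T/2$. On the other hand, $\E\|X_n\|^2=n+1$ and \eqref{eq:moment} give $\int_{-T/2}^{T/2}|\Psi|=O_P(n^2)$. We may therefore insert $\chi(s/L)$ at a negligible cost, and Corollary \ref{cor:zeros} applies with $d=1$ and $b_1=0$.
\end{proof}

\section{Line formation}
\begin{proof}[Proof of Theorem \ref{thm:lines}]
(a) Given $M$, the function $f$ is a Gaussian analytic function. By the Edelman--Kostlan formula \cite[Section 2.4]{HKPV}, its zeros have intensity
\[
\frac1{4\pi}\partial_u^2\log\int e^{2us-s^2}M(\dd s)=\Lambda(u),\qquad u=\Re\zeta .
\]
Transfer $G$ to a field $\mathsf G$ on the upper half-plane by $s=i\frac{1-z}{1+z}$, which equals $\tan\frac\theta2$ on $\T$. The derivative $\mathsf G'$ has covariance $-(s-\bar s')^{-2}$, so it is stationary and mixing under real translations. It determines $M$.

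Translation by $a$ corresponds to an automorphism of $\D$ with $|\phi'|=\frac{1+s^2}{1+(s+a)^2}$ on $\T$. By Lemma \ref{lem:mobius} and \eqref{eq:M}, the measure determined by $\mathsf G'(\cdot+a)$ is a constant multiple of $M(\cdot+a)$. Since $\Lambda$ is insensitive to constant factors, it is stationary and ergodic. For the same reason, $\cZ$ is invariant under horizontal translations. A vertical translation multiplies the noise by $e^{iys}$ and preserves even the conditional law.

Let $m(u)$ be the mean of the probability measure in \eqref{eq:Lambda}. Then $m'=2\pi\Lambda$, and $m(u)-u$ is stationary. Thus $\frac1L\int_0^L\Lambda\to\frac1{2\pi}$ in probability. The ergodic theorem for the non-negative process $\Lambda$ gives $\E\Lambda=\frac1{2\pi}$.

(b) As $M$ has no atoms, the group of multiplications by $e^{iys}$ on $L^2(M)$ has continuous spectrum. By the Fomin--Grenander--Maruyama theorem, the Gaussian flow $y\mapsto f(\cdot+iy)$ is ergodic given $M$. Apply the ergodic theorem and (a).

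(c) Adding to $G$ a polynomial $p$ with $p(0)=0$ multiplies $M_\T$ by $e^{2\Re p}$. By the Cameron--Martin theorem, this produces an equivalent law. Since $M_\T$ has full support, the normalizations of $e^{2\Re p}M_\T$, over polynomials $p$ with coefficients in $\mathbb Q+i\mathbb Q$, are almost surely weakly dense among the probability measures on $\T$. There are countably many such $p$. Hence $M_\T/M_\T(\T)$ lies in any non-empty weakly open set with positive probability.

The map from this measure to $\Lambda\in C(\R)$ is continuous except at $\delta_\pi$, because the functions $s^je^{2us-s^2}(1+s^2)^2$ extend continuously to $\T$. For $M$ proportional to $\delta_\omega+\delta_{-\omega}$, we get $\Lambda(u)=\omega^2/(\pi\cosh^2(2\omega u))$. So every neighborhood of this profile has positive probability. By ergodicity, the translates of $\Lambda$ visit it at arbitrarily large times.
\end{proof}

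\begin{proof}[Proof of Corollary \ref{cor:strip}]
Let $B=[a,b]\times[0,1]$, and let $N_n(z)$ be the number of zeros in $z+\ell_nB$. The quantity of interest is $c(x)^{-1}\int_\R N_n(x+iy)\dd y$. Counting all zeros gives the exact identity
\[
\int_\C N_n\,\dd\mathcal L=n\ell_n^2\mathcal L(B)=\mathcal L(\cE_\tau)\,\E\cZ(B).
\]
By Theorem \ref{thm:heat} and bounded convergence, it follows that for every $k\in\mathbb N$,
\[
\E\int_\C\big(N_n-\mathbf 1_{\cE_\tau}\min(N_n,k)\big)\dd\mathcal L\longrightarrow\mathcal L(\cE_\tau)\,\E(\cZ(B)-k)_+ .
\]
The integrand is non-negative, and the limit vanishes as $k\to\infty$. Since $x$ is uniform, it therefore suffices to study the average of $\min(N_n,k)$ over the chord through $x$.

For fixed $x$, write the $d$-th moment of this average as an integral over $(y_1,\dots,y_d)$. The joint statement of Theorem \ref{thm:heat} applies almost everywhere. Hence the moments converge to those of the bounded variable $\E[\min(\cZ(B),k)\mid M]$. As $k\to\infty$, this variable increases to $\int_a^b\Lambda$.

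By stationarity and the proof of Theorem \ref{thm:lines}(c), the variable $\int_a^b\Lambda$ exceeds any given level with positive probability. In particular, it is not deterministic.
\end{proof}

\end{document}
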